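\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ex}{\mathcal{E}_{\mathrm{data}}}
\newcommand{\Et}{\mathcal{E}_{\mathrm{thr}}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\title{\bf The Simes Test with Estimated Variances\\ under Arbitrary Correlation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Global tests in large regression models often combine $m$ dependent $t$- or $F$-tests. For the Simes combination, the standard guarantee under arbitrary dependence inflates the level by a factor of order $\log m$. We prove that the inflation is at most of order $\log\log m$, for every design, every covariance among Gaussian responses, and all residual degrees of freedom $\nu\ge3$. It is also at most of order $\log\nu$, however many tests there are. Bounds on the familywise error rate and the false discovery rate follow. The proof injects noise into the data by Brownian rotation, which preserves the null distribution. Under this noise the empirical distribution of the p-values solves a damped wave equation whose coefficients do not depend on the correlations. The noise is used only in the analysis, and the test is unchanged. We do not determine whether the inflation is bounded by a universal constant.
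\end{abstract}

\section{Introduction}

\subsection{The problem of combining dependent $t$- and $F$-tests}

Suppose that we have p-values $P_1,\dots,P_m$, with order statistics $P_{(1)}\le\dots\le P_{(m)}$, and wish to know whether any of the corresponding null hypotheses is false. The Simes test \cite{Simes} rejects at level $\alpha$ when
\[
S:=\min_{1\le i\le m}\frac{mP_{(i)}}{i}\le\alpha .
\]
It needs only a sort, and it is sensitive to sparse alternatives. Its rejection event is the event that the Benjamini--Hochberg (BH) procedure makes a discovery \cite{BH}.

The size of the test is $\alpha$ for independent p-values. Christ, Hall and Steinsaltz \cite{CHS} emphasize two features of regression that destroy independence: non-orthogonal predictors and estimated nuisance parameters. Their Stable Distillation restores independence by running a Markov chain on the data that preserves the null distribution. We ask how much error these two features can cause if the ordinary p-values are simply left as they are.

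With no information about the dependence, the size can reach $\alpha(1+\frac12+\dots+\frac1m)$ when this is below one \cite{Hommel83}. For two-sided Gaussian tests with \emph{known} variances, Wei \cite{Wei} recently reduced this to $e\alpha$ for every correlation matrix. His proof rests on the convexity of $-\log P_j$ as a function of the data. That property is lost when the variance is estimated, since the p-value is then constant along rays.

We show that, with estimated variances, the factor $\log m$ can still be reduced to $O(\log\log m)$. Like \cite{CHS}, we use a Markov process on the data that preserves the null distribution, but we never need to simulate it.

\subsection{Notation}

The letter $C$ denotes a universal constant that may change from line to line. We write $\widehat F(x)=m^{-1}\#\{j:P_j\le x\}$, so that $1/S=\sup_{x>0}\widehat F(x)/x$. Orthogonal projection onto a subspace $V$ is $\Pi_V$.

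On the rotation group $SO(d)$, the symbols $\P$ and $\E$ refer to Haar measure. We write $\nabla$ and $\Delta$ for the gradient and Laplacian of the bi-invariant metric. They are normalized so that $\Delta$ acts on functions of $Ou$, for a fixed unit vector $u$, as the Laplacian of the unit sphere. The heat semigroup is $T_s=e^{s\Delta}$.

For a function of $(t,O)\in\R\times SO(d)$, a prime is a derivative in $t$. The integral $\iint$ and the norms $\|\cdot\|_p$ are taken with respect to Lebesgue measure times Haar measure.

\subsection{OLS models with unknown variance}\label{sec:ols}

Let $A\in\R^{n\times q}$ be a matrix of background covariates with full column rank. Identify the orthogonal complement of its columns with $\R^d$, where $d=n-q$, and call projection onto this space \emph{residualizing}. We have two models in mind.

\emph{Many predictors.} Let $Y=A\zeta+X\beta+\sigma\epsilon$ with $\epsilon\sim N(0,I_n)$, where $\zeta$ and $\sigma>0$ are unknown. We test $\beta=0$ by computing an $F$-test for each of $m$ groups of columns of $X$, each of rank $k$ after residualizing. The groups may overlap, and $X$ is otherwise arbitrary. For $k=1$ these are the marginal p-values that form the input to the procedure of \cite{CHS}.

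\emph{Many responses.} Let $Y_j=A\zeta_j+X\beta_j+\epsilon_j$ for $j=1,\dots,m$, where $X$ has rank $k$ after residualizing. The rows of the error matrix $(\epsilon_1,\dots,\epsilon_m)$ are independent $N(0,\Sigma)$ vectors, and $\Sigma$ is any covariance matrix with positive diagonal. We test each $\beta_j=0$ by an $F$-test with its own variance estimate. This includes the usual two-sided one- and two-sample $t$-tests and one-way ANOVA.

\section{Rotatable Families}

Under the global null, both models have the following structure.

\begin{definition}\label{def}
Let $R_1,\dots,R_m$ be almost surely nonzero random vectors in $\R^d$ whose joint law is unchanged when one rotation is applied to all of them. Let $V_1,\dots,V_m$ be fixed subspaces of dimension $k\ge1$, and put $\nu=d-k$. The upper-tail $F_{k,\nu}$ p-values $P_1,\dots,P_m$ of the statistics
\[
\frac{|\Pi_{V_j}R_j|^2/k}{|R_j-\Pi_{V_j}R_j|^2/\nu}
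\]
form a \emph{rotatable family} with $\nu$ residual degrees of freedom.
\end{definition}

In the first model all the $R_j$ coincide, and in the second all the $V_j$ do. The definition also allows every response to be tested against every predictor. Our main result is the following.

\begin{theorem}\label{thm}
There is a universal constant $C_0\ge2$ such that every rotatable family with $\nu\ge3$ satisfies
\[
\P(S\le\alpha)\le K_{m,\nu}\,\alpha\quad\text{for all }0<\alpha<1,
\qquad\text{where }K_{m,\nu}=C_0\log\bigl(2+\min\{\nu,\log m\}\bigr).
\]
\end{theorem}

The constant does not depend on $k$, on the subspaces, or on the law of the $R_j$. The theorem concerns the order of the inflation. Our value of $C_0$ is far too large to serve as a practical correction, and we do not know whether the remaining logarithm is necessary.

By invariance we may apply an independent uniform rotation $O\in SO(d)$ to the $R_j$ and then condition on the original vectors. From now on, therefore, $R_j=Ou_j$ for fixed unit vectors $u_j$, and $O$ plays the role of the data.

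\section{Noise Injection by Rotation}

\subsection{The clock}

The angle $\theta_j\in[0,\pi/2]$ between $Ou_j$ and $V_j$ has density
\[
\rho(\theta)\propto\sin^{\nu-1}\theta\,\cos^{k-1}\theta .
\]
If $F$ is the corresponding distribution function, then $P_j=F(\theta_j)$. We index thresholds by their logarithm $t<0$ and set
\[
\theta(t)=F^{-1}(e^t),\qquad c(t)=\theta'(t)^2=\frac{e^{2t}}{\rho(\theta(t))^2},\qquad \kappa=\frac{c'}{c}.
\]
Roughly, $c(t)$ is the time that Brownian rotation needs to change a p-value near $e^t$ by a constant factor. This clock is the same for every test. In the tail it varies slowly when $\nu$ is large.

\begin{lemma}\label{L:clock}
Let $0<\delta\le1$ and $\delta(\nu-1)\ge8/5$. There is $t_*<0$, depending only on $\delta$, such that on $(-\infty,t_*]$ the function $\kappa$ is nondecreasing and
\[
\frac2\nu\le\kappa\le\frac{2\delta}{1+\delta}.
\]
\end{lemma}

We take $\delta=10^{-4}$ if $\nu>16000$, and $\delta=4/5$ if $3\le\nu\le16000$. For $t>t_*$ we \emph{redefine} $c$ by holding $\kappa$ equal to $\kappa(t_*)$. The conclusions of the lemma then hold on all of $\R$. In both cases $\kappa\le8/9$.

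\subsection{A wave equation}

The Simes test rejects when $\alpha e^{-t}\widehat F(e^t)$ reaches $1$. We smooth this function by injecting noise for an arbitrarily short time $\varepsilon>0$, and we discard the large p-values.

\begin{lemma}\label{L:wave}
There is a smooth function $U\ge0$ on $\R\times SO(d)$ that equals $\alpha e^{-t}T_\varepsilon[\widehat F(e^t)]$ for $t\le t_*-1$ and satisfies $\E U(t)\le\alpha$, $U'\ge-U$, and
\begin{equation}\label{wave}
c\,\Delta U=U''+U'+E,\qquad \|E\|_1\le C\alpha .
\end{equation}
For fixed $\varepsilon$, the function $U$ and each of its derivatives are bounded. Derivatives involving $t$ decay exponentially as $t\to-\infty$, and $U(t)=e^{t_*-t}U(t_*)$ for $t\ge t_*$.
\end{lemma}

Each test contributes a solution of the same linear equation, so no correlations appear in its coefficients. The rest of the argument uses only Lemmas \ref{L:clock} and \ref{L:wave}.

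\subsection{Long averages}

The Simes thresholds lie between $t_0:=\log(\alpha/m)$ and $\log\alpha$. We convert thresholds to time by
\[
h(t)=\int_{t_0}^t c(s)\,ds .
\]
For an interval $I\subset[0,\infty)$, we write $\av{z}{I}$ for the average of $z$ over $\{t:h(t)\in I\}$ with respect to $dh=c\,dt$. Since $c$ is increasing and $c'\ge2c/\nu$,
\begin{equation}\label{Lambda}
h(t)\le\Lambda c(t)\quad\text{for }t_0\le t\le1+\log\alpha,
\qquad \Lambda:=\min\{\nu/2,\,1+\log m\}.
\end{equation}

\begin{prop}\label{P:hopf}
Let $U^*=\sup_{H\ge c(t_0)/4}\av{U}{[0,H]}$. Then $\P(U^*\ge a)\le C\alpha/a$ for all $a>0$.
\end{prop}

A crossing of the Simes boundary keeps $U$ large for a fraction of order $1/\Lambda$ of the elapsed time. Proposition \ref{P:hopf} therefore gives size $O(\Lambda\alpha)$, which suffices for $\nu\le16000$. To replace $\Lambda$ by its logarithm we must control short excursions of $U$.

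\section{Filtering}

Throughout this section $\nu>16000$ and $\delta=10^{-4}$.

\subsection{A one-sided filter}

For the heat equation, the decay of a convex functional bounds the energy of the gradient. For \eqref{wave}, the same calculation bounds only the \emph{difference} between the energy in the data and the energy in the threshold. We separate the two with a filter. Put $\lambda=1/20$ and
\[
\K z(t)=\int_0^\infty\lambda e^{-\lambda s}z(t+s)\,ds,\qquad v=\K U .
\]
Since $v'=\K U'=\lambda(v-U)$, we have
\begin{equation}\label{harnack}
-v\le v'\le\lambda v,\qquad v\ge\frac{\lambda}{1+\lambda}U,\qquad \E v(t)\le\alpha .
\end{equation}
Thus $v$ retains every peak of $U$ up to a constant factor, but it can only rise slowly. Write $z\simeq\tilde z$ when $\|z-\tilde z\|_1\le C\alpha$, and let
\[
J(t)=\int_0^\infty e^{-\lambda s}|v'(t+s)|\,ds .
\]
The filtered function satisfies two approximate forms of \eqref{wave}.

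\begin{lemma}\label{L:filter}
There are a deterministic function $w:\R\to[\frac12,1]$ with $\int|w'|\le C$, and functions $Z$ and $Q$ with $|Z|\le(4\delta/\lambda)J$ and $|Q|\le4\delta J$, such that
\begin{align}
c\,\Delta v&\simeq v''+wv'-Z',\label{formI}\\
c\,\Delta v&\simeq v''+(1+\kappa)v'-Q.\label{formII}
\end{align}
\end{lemma}

\subsection{The energy bound}

Let $\psi(x)=(1+x)^{-3/2}$ and $\varphi(x)=\int_0^x\psi$, so that $0\le\varphi(x)\le\min\{x,2\}$. Define
\[
\Ex=\iint\psi(v)\,c\,|\nabla v|^2,\qquad \Et=\iint\psi(v)\,(v')^2 .
\]
The next proposition is the central estimate. It bounds the energy accumulated over all thresholds, with no dependence on $m$, $\nu$ or $\varepsilon$.

\begin{prop}\label{P:energy}
We have $\Ex+\Et\le C\alpha$. Moreover, $f=\varphi(v)$ and $g=wf$ satisfy
\begin{equation}\label{heat}
(g+r)'=c\,\Delta f-\varrho
\end{equation}
for some functions $r$ and $\varrho$, where
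\begin{equation}\label{heatbounds}
\iint c\,|\nabla f|^2+\|r\|_2^2+\|\varrho\|_1\le C\alpha .
\end{equation}
\end{prop}

\subsection{From energy to maxima}

Equation \eqref{heat} is a heat equation with controlled errors. We use it to compare the average of $g$ over a time interval with its average over an interval twice as long. About $\log\Lambda$ doublings lead from a single threshold to the long averages of Proposition \ref{P:hopf}.

\begin{prop}\label{P:max}
$\displaystyle\P\Bigl(\max_{t_0\le t\le\log\alpha}U(t)\ge\tfrac12\Bigr)\le C\alpha\log(2+\Lambda)$.
\end{prop}

Theorem \ref{thm} follows on letting $\varepsilon\to0$. All proofs are in Appendix \ref{proofs}.

\section{Connections to the Literature}

The Simes inequality holds with constant one under certain positive dependence conditions \cite{Sarkar,BY}, which two-sided tests with arbitrary correlation need not satisfy. For Gaussian statistics with known variances, Zhang \cite{Zhang} obtains constant one at sufficiently small levels for each fixed $m$, and Wei \cite{Wei} obtains constant $e$ in general. Dobriban \cite{Dobriban} shows that BH can exceed its nominal level for such statistics when some hypotheses are false. The invariance in Definition \ref{def} is the basis of rotation tests \cite{Langsrud}, which calibrate a statistic by simulation.

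Our problem also contains one from harmonic analysis. Take $k=1$ and a single response. Then $\widehat F(x)$ is the fraction of the lines $V_j$ that fall in the ball of measure $x$ around the response in $\nu$-dimensional projective space. Hence $1/S$ is the centered Hardy--Littlewood maximal function of the empirical distribution of the predictors. A bound on the size of the Simes test is a weak type $(1,1)$ inequality.

Stein and Str\"omberg \cite{SS} used the heat semigroup and the maximal ergodic theorem to obtain a constant linear in the dimension for Euclidean balls. Proposition \ref{P:hopf} adapts their idea. A linear bound also holds on spheres \cite{Li}, and it gives size $O(\nu\alpha)$ in the case just described. In $\R^\nu$, Spector and Stockdale \cite{Spector} obtain $O(\sqrt\nu\log\nu)$ by combining a logarithmic bound for the heat semigroup with a pointwise comparison that loses $\sqrt\nu$. Proposition \ref{P:energy} allows us to avoid such a comparison. Bounded multipliers like $\varphi$ are a standard device for parabolic equations with measure data \cite{BG}, and the doubling argument is of Rademacher--Menshov type.

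\section{Application to Gene Testing}

In a differential expression study each gene is a response with its own variance, and the correlation between genes is unknown. This is the second model of Section \ref{sec:ols}. The true nulls form a rotatable family whatever the other genes do, so Theorem \ref{thm} has consequences beyond the global null. The second part below uses Su's linking argument \cite{Su}, as Wei did for known variances.

\begin{corollary}\label{C:fdr}
In the many-response model, let $\nu\ge3$ and $K=K_{m,\nu}$. The following hold for all $\Sigma$ and all $\beta_1,\dots,\beta_m$.
\begin{enumerate}
\item Closed testing with Simes tests at level $\alpha/K$ has familywise error rate at most $\alpha$.
\item BH at a level $\alpha\le1/K$ has false discovery rate at most $K\alpha\log\bigl(e/(K\alpha)\bigr)$.
\end{enumerate}
\end{corollary}

For a fixed target false discovery rate, it is thus enough to divide the BH level by a multiple of $\log\log m$. The Benjamini--Yekutieli correction \cite{BY} is of order $\log m$.

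In association studies, genes contain different numbers of variants, and different sets of samples may be available for different traits. Such tests can be sorted into classes, at a cost logarithmic in the number of classes.

\begin{corollary}\label{C:mixed}
Suppose that $m$ p-values are partitioned into $D$ rotatable families, each with at least three residual degrees of freedom. Whatever the dependence between the families,
\[
\P(S\le\alpha)\le C_0\,\alpha\,\bigl(1+2\log(2D)\bigr)\log(2+\log m).
\]
\end{corollary}

These results use spherical symmetry of the errors. They do not cover logistic regression for binary traits.

\clearpage
\begin{center}\Large Supplementary Materials\end{center}
\appendix

\section{Proofs}\label{proofs}

\subsection{Proof of Lemma \ref{L:clock}}

In this proof primes denote derivatives in $\theta$. Put $a=\nu-1$, $b=k-1$, $x=\sin^2\theta$ and $D=a-(a+b)x$. The function $\ell=(\log\rho)'$ satisfies
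\[
\ell=\frac{D}{\sqrt{x(1-x)}},\qquad -\ell'=\frac ax+\frac b{1-x}\ge a+b .
\]
We work on the range $0<x<x_*:=a/(a+b)$, where $D>0$. There
\[
B:=-\frac{\ell'}{\ell^2}=\frac{a(1-x)+bx}{D^2}=\frac1D+\frac{2bx}{D^2}
\]
increases from $1/a$ to $\infty$.

Let $z=F\ell/\rho$. Since $d\theta/dt=F/\rho$, we have $\kappa=2(F/\rho)'=2(1-z)$. Integration by parts gives
\[
F=\int_0^\theta\frac{\rho'}{\ell}=\frac\rho\ell-\int_0^\theta\rho B\ge\frac\rho\ell-BF,
\]
so $z\ge1/(1+B)$. Therefore
\[
\frac{dz}{dt}=z\bigl(1-(1+B)z\bigr)\le0 .
\]
As $\theta\to0$ we have $z\to(\nu-1)/\nu$. Hence $\kappa$ is nondecreasing and $2/\nu\le\kappa\le2B/(1+B)$.

Let $\theta_1$ be the point where $B=\delta$, and let $x_1=\sin^2\theta_1$. It remains to bound $F(\theta_1)$ from below in terms of $\delta$.

If $x\le x_*/7$, then $D\ge6a/7$ and $bx\le a/7$, so that $B\le14/(9a)<\delta$. Thus $x_1>x_*/7$, which means $a<7(a+b)x_1$. Also $b\le(a+b)(1-x_1)$, because $x_1<x_*$. It follows that
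\[
\ell(\theta_1)^2=\frac1\delta\Bigl(\frac a{x_1}+\frac b{1-x_1}\Bigr)\le\frac{8(a+b)}\delta .
\]
Since $-\ell'\ge a+b$ on $(0,\pi/2)$,
\[
1=\int\rho\le\rho(\theta_1)\int_\R e^{\ell(\theta_1)s-(a+b)s^2/2}\,ds\le\rho(\theta_1)\sqrt{\frac{2\pi}{a+b}}\;e^{4/\delta}.
\]
Finally $z\ge\frac12$ at $\theta_1$, so
\[
F(\theta_1)\ge\frac{\rho(\theta_1)}{2\ell(\theta_1)}\ge\frac18\sqrt{\frac\delta\pi}\,e^{-4/\delta}.
\]
Take $t_*$ to be the logarithm of the right side. \qed

\subsection{Proof of Lemma \ref{L:wave}}

Let $p_\varepsilon$ be the heat kernel of the unit sphere with respect to uniform probability. Define $\pi(\theta,O)$ as the average of
\[
p_\varepsilon(Ou_j,\ y_1\cos\theta+y_2\sin\theta)
\]
over $j$ and over uniform unit vectors $y_1\in V_j$ and $y_2\in V_j^\perp$. This function is smooth and positive, and $\E\pi(\theta)=1$. In these coordinates
\[
N(t):=T_\varepsilon[\widehat F(e^t)]=\int_0^{\theta(t)}\rho(\theta)\pi(\theta)\,d\theta .
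\]
The Laplacian has the same effect on either argument of $p_\varepsilon$. The divergence theorem, applied to the tube of angular radius $\theta(t)$ around each $V_j$, therefore gives $\Delta N=\rho\,\partial_\theta\pi$ at $\theta(t)$. From now on we regard $\pi$ as a function of $t$. Since $\theta'=\sqrt c$ and $\rho=e^t/\sqrt c$, for $t\le t_*$ we obtain
\[
N'=e^t\pi,\qquad c\,\Delta N=e^t\pi' .
\]

Choose a smooth $\chi:\R\to[0,1]$ that passes from $1$ to $0$ strictly inside $(t_*-1,t_*)$, with $|\chi'|+|\chi''|\le C$. Set
\[
U(t)=\alpha\int_{-\infty}^te^{s-t}\chi(s)\pi(s)\,ds=\alpha e^{-t}\Bigl(\chi(t)N(t)-\int_{-\infty}^t\chi'N\,ds\Bigr).
\]
Then $\E U\le\alpha$ and $U'+U=\alpha\chi\pi\ge0$, and $U$ has the stated form for $t\le t_*-1$ and for $t\ge t_*$. The function $\theta(t)$ and all its derivatives are $O(e^{t/\nu})$ as $t\to-\infty$. This gives the assertions about boundedness and decay.

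Applying $c\Delta$ and integrating by parts in $s$,
\[
c\,\Delta U=\alpha\chi\pi'-\alpha\chi'\pi+\alpha e^{-t}c(t)\int_{-\infty}^t\Bigl(\frac{\chi'e^s}{c}\Bigr)'\pi\,ds .
\]
Since $U''+U'=\alpha(\chi\pi)'$, equation \eqref{wave} holds with
\[
E=-2\alpha\chi'\pi+\alpha e^{-t}c(t)\int_{-\infty}^t\Bigl(\frac{\chi'e^s}{c}\Bigr)'\pi\,ds .
\]
This vanishes for $t\le t_*-1$. For larger $t$, the bounds $0\le\kappa\le8/9$ give $\E|E(t)|\le C\alpha e^{-(t-t_*)/9}$. \qed

\subsection{Proof of Proposition \ref{P:hopf}}

We use the Hopf--Dunford--Schwartz maximal ergodic theorem \cite[Section VIII.7]{DS}. For a measure-preserving Markov semigroup $T_s$ and an integrable $G\ge0$, it states that
\[
G^*=\sup_{u>0}\frac1u\int_0^uT_sG\,ds
\]
satisfies $\P(G^*\ge a)\le C\,\E G/a$. For each $\mu>0$, the function $\mu(\mu-\Delta)^{-1}G$ is a mixture of these time averages, so it is at most $G^*$.

Let $\chi_0$ be smooth, equal to $0$ for $t\le t_0-1$ and to $1$ for $t\ge t_0$, with values in $[0,1]$ and $|\chi_0'|+|\chi_0''|\le C$. For $H\ge c(t_0)/4$ put
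\[
\xi=\Bigl(1-\frac h{2H}\Bigr)_+,\qquad \eta=\chi_0\xi^2,\qquad W=\int_\R\eta\,c\,U\,dt .
\]
The function $\eta$ has compact support and a Lipschitz derivative. By \eqref{wave},
\[
\Delta W=\int(\eta''-\eta')U\,dt+\int\eta E\,dt .
\]
For almost every $t\ge t_0$,
\[
\eta''-\eta'\ge(1-\kappa)\frac cH\xi\ge\frac{c\,\eta}{9H}.
\]
On $[t_0-1,t_0]$ both $c$ and $|h|$ are at most $4H$. There $\eta$, $\eta'$, $\eta''$ and $c\eta/H$ are bounded by a universal constant. Hence
\[
\Bigl(\frac1{9H}-\Delta\Bigr)W\le G:=C\int_{t_0-1}^{t_0}U\,dt+C\int_\R|E|\,dt .
\]
The function $G$ does not depend on $H$, and $\E G\le C\alpha$. The resolvent preserves positivity, so $W\le9HG^*$. Since $\eta\ge\frac14$ where $0\le h\le H$, we also have $W\ge\frac H4\av{U}{[0,H]}$. Thus $U^*\le36G^*$. \qed

\subsection{Proof of Lemma \ref{L:filter}}

On the functions considered here, $\K$ is the inverse of $1-\lambda^{-1}\partial_t$. Put $z=v''+v'$, so that $U''+U'=z-z'/\lambda$. Then \eqref{wave} reads
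\[
\Delta U=(1-\lambda^{-1}\partial_t)\frac zc-\frac{\kappa z}{\lambda c}+\frac Ec .
\]
Apply $\K$ and multiply by $c$. Since $c$ is increasing, $|c\,\K(E/c)|\le\K|E|$. Therefore
\begin{equation}\label{filtered}
c\,\Delta v\simeq v''+v'-\Omega v''-\Omega v',
\end{equation}
where
\[
\Omega y(t)=\int_0^\infty\omega(t,s)\,y(t+s)\,ds,\qquad
\omega(t,s)=e^{-\lambda s}\kappa(t+s)\frac{c(t)}{c(t+s)}\in[0,2\delta e^{-\lambda s}].
\]
We have
\[
\partial_t\omega=e^{-\lambda s}\frac{c(t)}{c(t+s)}\Bigl[\kappa'(t+s)+\kappa(t+s)\bigl(\kappa(t)-\kappa(t+s)\bigr)\Bigr].
\]
Because $\kappa$ is monotone with values in $[0,2\delta]$,
\begin{equation}\label{BV}
\int_0^\infty\!\!\int_\R|\partial_t\omega|\,dt\,ds\le\int_0^\inf_{}\!\!\!\!\!\!\phantom{.}
\end{equation}
is finite; more precisely, the inner integral is at most $e^{-\lambda s}(2\delta+4\delta^2s)$, so the double integral is at most $C$. By \eqref{harnack}, both $\E v(t)$ and $\E|v'(t)|$ are at most $\alpha$. Hence
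\[
\Omega v'\simeq(\Omega v)',\qquad \Omega v''\simeq(\Omega v')' .
\]

Direct differentiation gives $(\Omega y)'=(\lambda+\kappa)\Omega y-\kappa y$. Using this with $y=v'$ in \eqref{filtered} proves \eqref{formII}, with
\[
Q=(1+\lambda+\kappa)\Omega v',\qquad |Q|\le4\delta J .
\]

For \eqref{formI}, let $\bar\omega(t)=\int_0^\infty\omega(t,s)\,ds$, so that $0\le\bar\omega\le2\delta/\lambda$ and $\int|\bar\omega'|\le C$. Set
\[
w=1-\bar\omega,\qquad Z=\Omega v-\bar\omega v+\Omega v' .
\]
Then
\[
Z(t)=\int_0^\infty\Bigl(\omega(t,s)+\int_s^\infty\omega(t,u)\,du\Bigr)v'(t+s)\,ds,
\]
which gives $|Z|\le(4\delta/\lambda)J$. Equation \eqref{filtered} becomes $c\Delta v\simeq v''+(wv)'-Z'$, and $w'v\simeq0$. \qed

\subsection{Proof of Proposition \ref{P:energy}}

We abbreviate $\psi(v)$ to $\psi$, and write $\dot\psi$ for the derivative of $\psi$ evaluated at $v$. Thus $|\dot\psi|\le\frac32\psi\le\frac32$.

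The function $c$ decays exponentially as $t\to-\infty$ and is $O(e^{2\delta t})$ as $t\to\infty$. Together with Lemma \ref{L:wave}, this shows that both energies are finite for fixed $\varepsilon$. It also shows that $v'$, $Z$ and $c|\nabla v|^2$ vanish at $t=\pm\infty$. This justifies the integrations by parts below.

By \eqref{harnack}, $1+v(t+s)\le e^{\lambda s}(1+v(t))$ for $s\ge0$. Hence
\[
(\sqrt\psi\,J)(t)\le\int_0^\infty e^{-\lambda s/4}\,(\sqrt\psi\,|v'|)(t+s)\,ds,
\]
and Minkowski's inequality gives
\begin{equation}\label{J}
\|\sqrt\psi\,J\|_2\le\frac4\lambda\,\Et^{1/2}.
\end{equation}

\emph{First multiplier.} Multiply \eqref{formI} by the bounded function $\varphi(v)$ and integrate. Let $\Phi(x)=\int_0^x\varphi$, so that $0\le\E\Phi(v(t))\le2\alpha$. Since $w$ is bounded and has bounded variation,
\[
\Bigl|\iint\varphi(v)\,wv'\Bigr|=\Bigl|\int w\,\frac d{dt}\E\Phi(v)\,dt\Bigr|\le C\alpha .
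\]
Integrating the other terms by parts gives
\[
-\Ex=-\Et+\iint\psi\,v'Z+O(\alpha).
\]
By \eqref{J} and the Cauchy--Schwarz inequality,
\begin{equation}\label{first}
\Ex\le\Bigl(1+\frac{16\delta}{\lambda^2}\Bigr)\Et+C\alpha\le2\Et+C\alpha .
\end{equation}

\emph{Second multiplier.} Multiply \eqref{formII} by $\psi v'$, which is at most $1$ in absolute value by \eqref{harnack}. Put
\[
\gamma=-\frac{\dot\psi\,v'}{2\psi}=\frac{3v'}{4(1+v)}\in\Bigl[-\frac34,\frac{3\lambda}4\Bigr].
\]
Integration by parts, first in $O$ and then in $t$, gives
\begin{align*}
\iint\psi v'\,c\,\Delta v
&=-\iint c\,\dot\psi\,v'|\nabla v|^2-\frac12\iint c\,\psi\,(|\nabla v|^2)'\\
&=\iint\Bigl(\gamma+\frac\kappa2\Bigr)\psi\,c\,|\nabla v|^2 .
\end{align*}
Similarly $\iint\psi v'v''=\iint\gamma\psi\,(v')^2$. Consequently
\[
\iint(1+\kappa+\gamma)\psi\,(v')^2=\iint\Bigl(\gamma+\frac\kappa2\Bigr)\psi\,c\,|\nabla v|^2+\iint\psi\,v'Q+O(\alpha).
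\]
The bounds on $\gamma$, $\kappa$ and $Q$, with \eqref{J}, yield
\[
\Bigl(\frac14-\frac{16\delta}\lambda\Bigr)\Et\le\Bigl(\frac{3\lambda}4+\delta\Bigr)\Ex+C\alpha .
\]
The coefficient on the left is $0.218$, and the one on the right is $0.0376$. Thus $\Et\le\frac15\Ex+C\alpha$. Combining this with \eqref{first} proves $\Ex+\Et\le C\alpha$.

\emph{The equation for $f$.} Let $E_1$ be the left side of \eqref{formI} minus its right side. By the chain rule,
\[
c\,\Delta f=\psi\,(v''+wv'-Z'+E_1)+\dot\psi\,c\,|\nabla v|^2 .
\]
So \eqref{heat} holds with
\[
r=\psi\,(v'-Z),\qquad
\varrho=\psi E_1+\dot\psi\,c\,|\nabla v|^2-w'f-\dot\psi\,v'(v'-Z).
\]
We have $|\nabla f|^2\le\psi|\nabla v|^2$ and $\E f(t)\le\alpha$. By \eqref{J}, also $\|\sqrt\psi Z\|_2^2\le C\Et$. The bound \eqref{heatbounds} now follows term by term. \qed

\subsection{Proof of Proposition \ref{P:max}}

We regard functions of $t\ge t_0$ as functions of $h\ge0$. Note that $dc/dh=\kappa\in[0,1]$. The dyadic interval $[(i-1)2^j,i2^j)$, with $i\ge1$ and $j\in\mathbb Z$, is said to have \emph{index} $i$.

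Put $L=\lceil\log_2(4e\Lambda)\rceil$. Let $\mathcal D$ be the collection of dyadic intervals $I$ whose index lies between $2$ and $2^L$ and which satisfy $\sup_Ic\le12|I|$. If $h\in I\in\mathcal D$, then $2^{-L}h\le|I|\le h$. Hence for every $h$,
\begin{equation}\label{overlap}
\#\{I\in\mathcal D:h\in I\}\le L+1,\qquad
\sum_{I\in\mathcal D:\,h\in I}\frac{c(h)}{|I|}\le24 .
\end{equation}

\emph{One doubling.} For an interval $I$ with left and right halves $I_-$ and $I_+$, put
\[
D_Iz=\tfrac12\bigl(\av{z}{I_+}-\av{z}{I_-}\bigr).
\]
The average over either half differs from the average over $I$ by $\pm D_Iz$. We have $|D_Iz|\le\av{|z|}{I}$, and also $D_Iz=\int_I\tau_I\,(dz/dh)\,dh$ for a tent function $0\le\tau_I\le\frac12$.

Write $T=T_{|I|}$. Equation \eqref{heat} gives $D_Ig=a_I+b_I$, where
\[
a_I=(1-T)D_Ig+\int_I\tau_I\,\Delta Tf\,dh-TD_Ir,\qquad
b_I=-T\int_I\tau_I\,\frac\varrho c\,dh .
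\]
Since $T$ is a contraction on $L^1$, the first part of \eqref{overlap} implies
\begin{equation}\label{b}
\sum_{I\in\mathcal D}\E|b_I|\le(L+1)\|\varrho\|_1\le CL\alpha .
\end{equation}

To bound $a_I$, recall that $g=wf$, where $w\le1$ does not depend on $O$. Jensen's inequality and contraction on $L^2$ give
\[
\E a_I^2\le\frac3{|I|}\int_I\Bigl(\E|(1-T)f|^2+|I|^2\,\E|\Delta Tf|^2+\E r^2\Bigr)dh .
\]
On an eigenspace of $-\Delta$ with eigenvalue $\mu$, both $1-T$ and $|I|\Delta T$ have norm at most $\min\{1,|I|\mu\}$. Moreover,
\[
\sum_{j\in\mathbb Z}2^{-j}\min\{1,2^j\mu\}^2\le4\mu .
\]
We use these facts for the first two terms, and the second part of \eqref{overlap} with $dh=c\,dt$ for the third. The result is
\begin{equation}\label{a}
\sum_{I\in\mathcal D}\E a_I^2\le C\iint c\,|\nabla f|^2+C\|r\|_2^2\le C\alpha .
\end{equation}

\emph{Long averages of $g$.} Let $H\ge c(t_0)/4$, and define $t_H$ by $h(t_H)=H$. Then $c(t_H)\le c(t_0)+H\le5H$, so
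\[
h(t_H+s)\le H(1+5se^{2\delta s})\qquad(s\ge0).
\]
Since $g\le v=\K U$, the function $c$ is increasing, and $2\delta<\lambda$,
\begin{align}
\av{g}{[0,H]}
&\le\frac1H\int_0^\infty\lambda e^{-\lambda s}\int_{t_0}^{t_H+s}Uc\,dt\,ds\notag\\
&\le U^*\int_0^\infty\lambda e^{-\lambda s}(1+5se^{2\delta s})\,ds\le CU^* .\label{long}
\end{align}

\emph{A crossing.} Suppose that $U(t_1)\ge\frac12$ for some $t_1\in[t_0,\log\alpha]$. Because $U'\ge-U$, we have $U\ge1/(2e)$ on $[t_1,t_1+1]$. By \eqref{harnack}, $g\ge g_0$ on this interval for a universal constant $g_0>0$.

The time interval $[h(t_1),h(t_1+1)]$ has length at least $c(t_1)$. It therefore contains a dyadic interval $I_0$ with $|I_0|\ge c(t_1)/4$. On $I_0$ we have $c\le e\,c(t_1)\le4e|I_0|$, so by \eqref{Lambda} the index of $I_0$ is at most $4e\Lambda$.

Starting from $I_0$, pass to the dyadic parent for as long as the current index exceeds $2$. This takes at most $L$ steps. Every parent $I$ that occurs has index at least $2$ and satisfies
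\[
\sup_Ic\le4e|I_0|+|I|\le12|I|,
\]
so it belongs to $\mathcal D$. The last interval is $[0,H)$ or $[H/2,H)$ for some $H\ge c(t_0)/4$. By \eqref{long} and the Cauchy--Schwarz inequality,
\[
g_0\le\av{g}{I_0}\le CU^*+\Bigl(L\sum_{I\in\mathcal D}a_I^2\Bigr)^{1/2}+\sum_{I\in\mathcal D}|b_I| .
\]
One of the three terms on the right is at least $g_0/3$. Proposition \ref{P:hopf}, and Markov's inequality with \eqref{a} and \eqref{b}, bound the probability of this by $CL\alpha$. \qed

\subsection{Proof of Theorem \ref{thm}}

We first check that the conclusion of Proposition \ref{P:max} also holds for $3\le\nu\le16000$. Suppose that $U(t_1)\ge\frac12$ with $t_1\in[t_0,\log\alpha]$. Then $U\ge1/(2e)$ on $[t_1,t_1+1]$. Taking $H=h(t_1+1)$, which lies between $c(t_1)$ and $e\Lambda c(t_1)$, gives $U^*\ge1/(2e^2\Lambda)$. Since $\Lambda\le8000$, Proposition \ref{P:hopf} bounds the probability of this by $C\alpha$.

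Now put $s_i=\log(i\alpha/m)$. We have $S\le\alpha$ exactly when
\begin{equation}\label{cross}
\alpha e^{-s_i}\widehat F(e^{s_i})\ge1
\end{equation}
for some $i\le m$.

Consider the indices with $s_i\le t_*-1$. As $\varepsilon\to0$, each $U(s_i)$ converges in $L^1$ to the left side of \eqref{cross}. There are finitely many indices, and our bounds are uniform in $\varepsilon$. Hence \eqref{cross} holds for one of them with probability at most $C\alpha\log(2+\Lambda)$.

If \eqref{cross} holds with $s_i>t_*-1$, then the integer $l=\lceil s_i\rceil\le0$ satisfies $\widehat F(e^l)\ge e^{l-1}/\alpha$. By Markov's inequality this has probability at most $e\alpha$ for each $l$. There are at most $|t_*|+2$ such integers, and $t_*$ takes one of two universal values.

Adding the two bounds and recalling the definition of $\Lambda$ completes the proof. \qed

\subsection{Proof of Corollary \ref{C:fdr}}

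We may assume that there are $m_0\ge1$ true nulls. Let $S_0$ be their Simes p-value. Their residualized responses are residualized Gaussian errors with independent, identically distributed rows, so they satisfy Definition \ref{def}. Theorem \ref{thm} gives $\P(S_0\le a)\le Ka$ for every $a>0$.

Closed testing rejects a true hypothesis only if it rejects the intersection of all the true hypotheses. This proves the first claim.

For the second, suppose that BH makes $R$ rejections, of which $V\ge1$ are false. The $V$th smallest null p-value is then at most $\alpha R/m$, so $S_0\le\alpha R/V$. The false discovery proportion is therefore at least $x$ with probability at most $\min\{1,K\alpha/x\}$. Integrating over $0<x\le1$ gives the result. \qed

\subsection{Proof of Corollary \ref{C:mixed}}

We follow the summation argument of Stein and Weiss \cite{SW}. Let family $l$ contain a fraction $\pi_l$ of the tests, and let $M_l$ be the reciprocal of its Simes p-value. With $K=C_0\log(2+\log m)$, Theorem \ref{thm} gives $\P(M_l\ge x)\le K/x$ for all $x>0$. Also $1/S\le\sum_l\pi_lM_l$.

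The event that $\pi_lM_l\ge1/\alpha$ for some $l$ has probability at most $K\alpha$. Outside this event, $S\le\alpha$ implies
\[
\sum_l\pi_l\Bigl(\min\Bigl\{M_l,\frac1{\alpha\pi_l}\Bigr\}-\frac1{2\alpha}\Bigr)_+\ge\frac1{2\alpha}.
\]
Integrating the tail bound shows that the left side has expectation at most
\[
K\sum_l\pi_l\log(2/\pi_l)\le K\log(2D).
\]
Markov's inequality completes the proof. \qed

\end{document}
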